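\documentclass[letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rc}[1]{\|#1\|_{\mathrm{rc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vecc}{\mathbf{vec}}

\title[Grothendieck's theorem in the row ball]{Grothendieck's theorem in the row ball, and the cotype of the trace class modulo triangular matrices}
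\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a noncommutative version of Bourgain's Grothendieck theorem for $H^\infty$. It holds for the bounded noncommutative functions in the row ball, and it passes, by Pick interpolation near the boundary, to operator-valued $H^\infty$ and to the algebra of upper triangular operators. In particular the quotient of the trace class by its triangular part has cotype $2$, which answers a question of Pisier. The main tool is a procedure for preconditioning an arbitrary vector of the Fock space by constant matrix weights. Finally we show that $\cL_d$ fails the approximation property when $d\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{}
In this paper we extend Grothendieck's theorem to triangular matrices. The theorem was extended to $C^*$-algebras by Pisier and Haagerup, and to the disk algebra by Bourgain; the problem is to allow noncommutativity and analyticity at the same time. We first solve it in the row ball, and then use the boundary interpolation theorem of Augat, Jury and Pascoe \cite{AJP20} to reach matrix-valued functions. We begin by describing the problem and stating the results.

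\subsection{Bourgain's theorem and triangular matrices}

Let $\ep=(\ep_1,\dots,\ep_m)$ be uniformly distributed on $\Omega=\{-1,1\}^m$, and let $\E$ denote expectation. A Banach space has {\bf cotype $2$} if there is a constant $C$ such that
\[
 \Big(\sum_{i=1}^m\|x_i\|^2\Big)^{1/2}\leq C\,\E\Big\|\sum_{i=1}^m\ep_ix_i\Big\|
\]
for all finite sequences $(x_i)$ in the space. The classical example is $L^1$. Bourgain \cite{Bou84} proved that $L^1/H^1_0$ is another, and that the disk algebra satisfies Grothendieck's theorem; simpler proofs were found by Kislyakov \cite{Kis91} and Pisier \cite{Pis92b}. On the noncommutative side, the trace class $S_1$ has cotype $2$ \cite{TJ74}, and $C^*$-algebras satisfy Grothendieck's theorem provided that both row and column norms are used \cite{Pis78,Haa85}.

The matrix analog of $H^\infty$ is the algebra $\cT\subset B(\ell^2)$ of upper triangular operators. Its predual is $S_1/T_1$, where $T_1$ is the space of strictly upper triangular trace class matrices. Closely related is the algebra $H^\infty(B(\ell^2))$ of bounded analytic functions $\D\to B(\ell^2)$, with predual $L^1(S_1)/H^1_0(S_1)$. Pisier extended much of the interpolation theory of Hardy spaces to these settings \cite{Pis92a}, and raised the question whether Bourgain's theorem extends as well; see the surveys \cite[Section 8]{PX03} and \cite{Pis12}. We know of no earlier proof that these quotients have any finite cotype. We prove:

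\begin{theorem}\label{thm:cotype}
The spaces $S_1/T_1$ and $L^1(S_1)/H^1_0(S_1)$ have cotype $2$.
\end{theorem}

\subsection{Grothendieck's theorem in $\cL_d$}

Fix $1\leq d<\infty$. Write $\cM_{k\times n}$ for the complex $k\times n$ matrices, and $\cM_n=\cM_{n\times n}$. The {\em row ball} $\B^d$ consists of the tuples $X\in\cM_n^d$, of all sizes $n$, with $\|\sum X_iX_i^*\|<1$. The {\em Fock space} $\cF$ has an orthonormal basis $(e_w)$ indexed by the words in $d$ letters, and $\cL_d$ is the weakly closed unital algebra generated by the shifts $L_ie_w=e_{iw}$. Popescu \cite[Theorem 3.1]{Pop06} identified $\cL_d$, completely isometrically, with the algebra of bounded nc functions on $\B^d$. In particular $\cL_1=H^\infty$.

For a finite sequence of operators $a=(a_1,\dots,a_m)$ put
\[
 \rc{a}=\max\Big\{\Big\|\sum a_ia_i^*\Big\|^{1/2},\ \Big\|\sum a_i^*a_i\Big\|^{1/2}\Big\}.
\]
We say that an operator algebra $\cA$ has the {\bf Khintchine property} with constant $C$ if, for every $m$ and all $a_1,\dots,a_m\in\cA$, there is a function $F:\Omega\to\cA$ with
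\[
 \E(\ep_iF)=a_i\quad(i=1,\dots,m),\qquad \max_{\ep\in\Omega}\|F(\ep)\|\leq C\rc{a}.
\]
For $\cA=B(\ell^2)$ this is the dual form of the noncommutative Khintchine inequality of Lust-Piquard and Pisier \cite{LPP91}. Our task is to keep the values of $F$ analytic.

\begin{theorem}\label{thm:ball}
There is an absolute constant $C\geq1$ such that $\cL_d$ has the Khintchine property with constant $C$ for every $d$.
\end{theorem}

\begin{theorem}\label{thm:GT}
Let $\cA$ be $\cL_d$, $H^\infty(B(\ell^2))$, or $\cT$. Then $\cA$ has the Khintchine property with the same constant $C$, and the following hold.
\begin{enumerate}[\rm(a)]
\item The dual $\cA^*$ has cotype $2$ with constant $C$.
\item Every bounded linear map $u$ from $\cA$ to a Hilbert space satisfies
\[
 \Big(\sum\|u(a_i)\|^2\Big)^{1/2}\leq C\|u\|\rc{a}.
\]
\item Every bounded, separately weak-$*$ continuous bilinear form $\Phi$ on $\cA\times\cA$ satisfies
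\[
 \Big|\sum\Phi(a_i,b_i)\Big|\leq 3C^3\|\Phi\|\rc{a}\rc{b}.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:cotype} is contained in (a), since the predual of $\cA$ is a subspace of $\cA^*$. We do not treat general subdiagonal algebras, and our value of $C$ is very large.

\subsection{Constant weights and preconditioning}

Constant weights also appear in the work of Augat, Jury and Pascoe \cite{AJP20}. If $X\in\B^d$ generates $\cM_n$, they express the least norm of a solution of $f(X)=Y$ as
\[
 \|P_X^{-1/2}(I\otimes Y)P_X^{1/2}\|,\qquad P_X=\sum_w\vecc(X^w)\vecc(X^w)^*.
\]
They show that, along the ray to an irreducible row co-isometry, the normalized {\em elementary Pick matrix} $P_X$ tends to a matrix $\overline W\otimes I$. Such a constant weight commutes with $I\otimes Y$, so it costs nothing, however badly conditioned $W$ may be. In \cite[Section 8]{AJP20} they use the same freedom to {\em precondition} a direct sum of points, by rescaling the summands separately.

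Our preconditioning is analogous, with a vector in place of a point. Analytic truncation is easy relative to any constant matrix weight. We attach to a vector a condition number, which measures how far it is from being adapted to such a weight. We then split the vector into two pieces and rescale the pieces separately. This lowers the condition number from $2^N$ to $2^{3N/4}$, and it can be done and undone by analytic contractions with an error $O(N^{-1/2})$. The errors are summable under iteration, however large $N$ was at the outset.

Decomposing a weight into levels and truncating analytically on each level is the method of Bourgain and Kislyakov. The new points are the repeated splitting over matrix algebras, which needs neither a trace nor a pointwise modulus, and a smoothing argument which lets one cutoff serve for both rows and columns.

\subsection{Readers' guide}
Section~\ref{sec:prelims} constructs two kinds of analytic cutoff for a constant weight. The preconditioning is carried out in Section~\ref{sec:precondition}, and applied to random sums in Section~\ref{sec:random}. Theorem~\ref{thm:ball} is proved in Section~\ref{sec:ball}. The boundary theorem of \cite{AJP20} enters in Section~\ref{sec:boundary}, where we pass from $\cL_2$ to matrix-valued functions in the disk, and Section~\ref{sec:GT} completes the proof of Theorem~\ref{thm:GT}. In Section~\ref{sec:remarks} we use the boundary theorem again to show that $\cL_d$ fails the approximation property for $d\geq2$.

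\section{Preliminaries. Constant weights and analytic cutoffs}
\label{sec:prelims}

We use the following standard facts \cite{Pop95,DP99}. The algebra $\cL_d$ is the commutant of the right shifts $R_ie_w=e_{wi}$. Each $a\in\cM_{k\times n}(\cL_d)$ has a Fourier series $\sum_wa_w\otimes L^w$, whose Ces\`aro means have norm at most $\|a\|$ and converge strongly to $a$. The map $a\mapsto a(0)=a_\varnothing$ is multiplicative.

We identify $\C^n$ with the constants in $\cF^n$, so that $\langle ax,y\rangle=\langle a(0)x,y\rangle$ for constants $x,y$. We also let $\cL_d$ act on the first factor of $\cH=\cF\otimes\ell^2$.

\begin{definition}
A {\bf weight} is a positive definite matrix $\rho\in\cM_n$. For $a\in\cM_{k\times n}(\cL_d)$ put
\[
 \|a\|_\rho^2=\sum_w\tr(a_w\rho a_w^*)=\sum_{j=1}^n\|ax_j\|^2,
\]
where the constants $x_1,\dots,x_n$ are the columns of $\rho^{1/2}$. For $\xi\in\cH^n$ put
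\[
 |\xi|_\rho=\sup\{\|a\xi\|:\|a\|_\rho\leq1\}\in[0,\infty],
\]
where $a$ runs over polynomial matrices with $n$ columns and any number of rows. Finally put
\[
 \cD_\rho=\{\zeta\in\cH^n:|\zeta|_\rho\leq1\},\qquad
 |\xi|_\rho^*=\sup_{\zeta\in\cD_\rho}|\langle\xi,\zeta\rangle|.
\]
\end{definition}

The quantities $|\cdot|_\rho$ and $|\cdot|^*_\rho$ play the roles of the $L^\infty$ and $L^1$ norms. The set $\cD_\rho$ is closed, convex and balanced. Taking $a$ to be a multiple of $I$ shows that it is bounded, so $|\xi|_\rho^*$ is always finite. For matrices $g,a$ over $\cL_d$ of compatible sizes, and $|\xi|_\rho<\infty$, we have
\begin{equation}\label{eqn:basic}
 \|ga\|_\rho\leq\|g\|\,\|a\|_\rho,\qquad \|a\xi\|\leq\|a\|_\rho\,|\xi|_\rho .
\end{equation}
The second inequality follows from the polynomial case by taking Ces\`aro means.

The first cutoff makes a given function bounded. The factorization used in its proof is due to Popescu \cite{Pop95}; we include the short argument.

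\begin{lemma}\label{lem:truncate}
For every $g\in\cM_{1\times n}(\cL_d)$ there is $c\in\cM_n(\cL_d)$ such that
\[
 \|c\|\leq1,\qquad\|gc\|\leq1,\qquad\|I-c\|_\rho\leq\|g\|_\rho\quad\text{for every weight }\rho.
\]
\end{lemma}

\begin{proof}
Give $\cF^n$ the equivalent inner product $\langle x,y\rangle+\langle gx,gy\rangle$. Since $g$ intertwines the right shifts, they are still isometries with orthogonal ranges. Let $\mathcal E$ be the orthogonal complement of $\sum_iR_i\cF^n$ in the new inner product; it has dimension $n$. The spaces $R^w\mathcal E$ are mutually orthogonal, and their span is dense because $\bigcap_k\sum_{|w|=k}R^w\cF^n=\{0\}$. Hence there is a unitary $b$ from the new space onto the old one which commutes with the $R_i$. Thus
\[
 b,\ b^{-1}\in\cM_n(\cL_d),\qquad b^*b=I+g^*g.
\]
The matrix $b(0)$ is invertible. Multiplying $b$ on the left by a constant unitary, we may assume that $b(0)$ is positive definite.

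Put $c=b^{-1}$. Then $c^*c+c^*g^*gc=I$, which gives the first two claims. Since $2-2/t\leq t^2-1$ for $t>0$, every constant $x$ satisfies
\begin{align*}
 \|(I-c)x\|^2&\leq2\|x\|^2-2\langle b(0)^{-1}x,x\rangle\\
 &\leq\|b(0)x\|^2-\|x\|^2\leq\|bx\|^2-\|x\|^2=\|gx\|^2.
\end{align*}
Now sum over the columns of $\rho^{1/2}$.
\end{proof}

The second cutoff is a peak function for a vector which is small in $|\cdot|^*_\rho$.

\begin{lemma}\label{lem:peak}
Let $h\in\cH^n$ and $\alpha,\beta>0$, and suppose that $|h|_\rho^*\leq\alpha\beta$. Then there is $u\in\cM_n(\cL_d)$ such that
\[
 \|2u-I\|\leq1,\qquad\|u\|_\rho\leq\alpha,\qquad\|(I-u)h\|\leq\beta.
\]
\end{lemma}

\begin{proof}
Consider the set of all vectors $a^*y$, where $k\geq1$, $a$ is a $k\times n$ polynomial matrix with $\|a\|_\rho\leq1$, and $y\in\cH^k$ has norm at most $1$. It is balanced. It is convex, as one sees by stacking $\sqrt s\,a$ on $\sqrt{1-s}\,a'$ and $\sqrt s\,y$ on $\sqrt{1-s}\,y'$. Its polar is $\cD_\rho$, so by the bipolar theorem its closure is $\{|\cdot|_\rho^*\leq1\}$. We may therefore write
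\[
 h=a^*y+h',\qquad\|a\|_\rho\leq\alpha,\quad\|y\|\leq\beta,\quad\|h'\|\leq\beta/2.
\]
The relations $L_i^*L_j=\delta_{ij}I$ give $a^*a=\re v$, where $v$ is the polynomial
\[
 v=\sum_wa_w^*a_w\otimes I+2\sum_w\sum_{w'\neq\varnothing}a_w^*a_{ww'}\otimes L^{w'}.
\]
Note that $v(0)\geq0$ and $\tr(\rho\,v(0))=\|a\|_\rho^2$.

As $\re v\geq0$, the operator $r=(I+v)^{-1}$ exists. It commutes with the right shifts, so it lies in $\cM_n(\cL_d)$. From $r+r^*=r(2I+v+v^*)r^*$ we get
\[
 ra^*ar^*=\re r-rr^*=\tfrac14I-(r-\tfrac12I)(r-\tfrac12I)^*.
\]
Hence $\|r-\frac12I\|\leq\frac12$ and $\|ra^*\|\leq\frac12$. Put $u=I-r$. Then $\|2u-I\|\leq1$ and $\|rh\|\leq\frac12\|y\|+\|h'\|\leq\beta$. The inequality $\|2u-I\|\leq1$ says that $u^*u\leq\re u$, and $u(0)=v(0)(I+v(0))^{-1}\leq v(0)$. Therefore
\[
 \|u\|_\rho^2\leq\tr(\rho\,u(0))\leq\tr(\rho\,v(0))\leq\alpha^2.\qedhere
\]
\end{proof}

\section{Preconditioning and the condition number of a vector}
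\label{sec:precondition}

We think of $|\xi|_\rho|\xi|_\rho^*$ as the condition number of a unit vector $\xi$ relative to $\rho$. We must treat a family of vectors with a single weight. A {\em random} vector or matrix will mean a function on the finite set $\Omega$, and $\|\xi\|_{L^2}=(\E\|\xi\|^2)^{1/2}$. Weights, and the maps $\Gamma$ below, are never random.

\begin{definition}
A random vector $\xi$ in $\cH^n$ is {\bf $(\rho,N)$-conditioned} if
\[
 \|\xi\|_{L^2}\leq1,\qquad\max_\Omega|\xi|_\rho\leq1,\qquad\E|\xi|_\rho^*\leq2^N.
\]
\end{definition}

\begin{lemma}\label{lem:step}
Let $\xi$ be a $(\rho,N)$-conditioned random vector in $\cH^n$, with $N\geq36$. There are a weight $\rho'\in\cM_{2n}$, a $1$-Lipschitz map $\Gamma:\cH^n\to\cH^{2n}$, and random contractions $p\in\cM_{n\times2n}(\cL_d)$ and $q\in\cM_{2n\times n}(\cL_d)$, such that $\xi'=\Gamma(\xi)$ is $(\rho',3N/4)$-conditioned and
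\[
 \|q\xi-\xi'\|_{L^2}\leq\frac6{\sqrt N},\qquad\|p\xi'-\xi\|_{L^2}\leq\frac6{\sqrt N}.
\]
\end{lemma}

\begin{proof}
We first choose the level at which to split. For $t>0$ let $\Pi_t$ be the nearest point map onto the closed convex set $t\cD_\rho$. Put
\[
 \eta_t=\Pi_t(\xi),\qquad h_t=\xi-\eta_t,\qquad\mu_t=t|h_t|_\rho^*.
\]
The nearest point satisfies $\re\langle h_t,\zeta-\eta_t\rangle\leq0$ for all $\zeta\in t\cD_\rho$, so $\mu_t=\re\langle h_t,\eta_t\rangle$. Also $|\langle h_t,\eta_{t/2}\rangle|\leq\mu_t/2$. Hence
\[
 \|h_{t/2}\|^2\geq\|h_t\|^2+2\re\langle h_t,\eta_t-\eta_{t/2}\rangle\geq\|h_t\|^2+\mu_t.
\]
Since $\|h_t\|\leq\|\xi\|$, telescoping gives $\sum_{j\geq0}\E\mu_{2^{-j}}\leq1$. The interval $[N/3,2N/3]$ contains at least $N/4$ integers, so we can fix a number $t$ with
\[
 2^{-2N/3}\leq t\leq2^{-N/3},\qquad\E\mu_t\leq4/N.
\]
From now on we drop the subscript $t$.

Define $\Gamma(x)=(\Pi(x),x-\Pi(x))$. Adding the nearest point inequalities for $x$ and $y$ gives
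\[
 \re\big\langle\Pi(x)-\Pi(y),\ (x-\Pi(x))-(y-\Pi(y))\big\rangle\geq0,
\]
so $\Gamma$ is $1$-Lipschitz. As $\Gamma(0)=0$, the vector $\xi'=(\eta,h)$ has $\|\xi'\|_{L^2}\leq1$.

Next we rescale the two pieces by putting
\[
 \rho'=2t^2\rho\oplus8\rho.
\]
We have $|\eta|_\rho\leq t$ and $|h|_\rho\leq2$. So for a polynomial matrix $a=[\,a'\ \ a''\,]$,
\[
 \|a\xi'\|\leq t\|a'\|_\rho+2\|a''\|_\rho\leq\|a\|_{\rho'},
\]
that is, $|\xi'|_{\rho'}\leq1$. If $(\zeta',\zeta'')\in\cD_{\rho'}$, then testing against $[\,a'\ \ 0\,]$ and $[\,0\ \ a''\,]$ shows that $|\zeta'|_\rho\leq\sqrt2\,t$ and $|\zeta''|_\rho\leq2\sqrt2$. Since $|h|^*_\rho=\mu/t$ and $|\eta|^*_\rho\leq|\xi|^*_\rho+\mu/t$, it follows that
\[
 |\xi'|_{\rho'}^*\leq\sqrt2\,t|\eta|_\rho^*+2\sqrt2\,|h|_\rho^*\leq\sqrt2\,\big(t|\xi|_\rho^*+3\mu/t\big).
\]
Thus $\E|\xi'|_{\rho'}^*\leq4\sqrt2\cdot2^{2N/3}\leq2^{3N/4}$, and $\xi'$ is $(\rho',3N/4)$-conditioned.

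It remains to implement the splitting analytically. At each point of $\Omega$, apply Lemma~\ref{lem:peak} to $h$ with $\beta=(\mu+\frac1{2N})^{1/2}$ and $\alpha=\beta/t$. By \eqref{eqn:basic}, the resulting $u$ satisfies
\[
 \|u\eta\|\leq\beta,\qquad\|(I-u)h\|\leq\beta.
\]
Put
\[
 p=\begin{bmatrix}I-u&u\end{bmatrix},\qquad q=\begin{bmatrix}I-u\\u\end{bmatrix}.
\]
With $\theta=2u-I$ we have $pp^*=\frac12(I+\theta\theta^*)$ and $q^*q=\frac12(I+\theta^*\theta)$, so $p$ and $q$ are contractions. The two components of $q\xi-\xi'$ are $\pm((I-u)h-u\eta)$, and $p\xi'-\xi=-u\eta-(I-u)h$. Both errors therefore have norm at most $\sqrt8\,\beta$, and $8\E\beta^2\leq36/N$.
\end{proof}

Call a vector of $\cH$ a {\em polynomial vector} if it is a finite sum $\sum e_w\otimes y_w$. The point of the next result is that $K$ depends only on $\delta$.

\begin{proposition}\label{prop:precondition}
For each $0<\delta<1$ there is a constant $K=K(\delta)$ with the following property. Let $\xi$ be a random polynomial vector in $\cH$ with $\|\xi\|_{L^2}\leq1$. Then there are an integer $n$, a weight $\rho\in\cM_n$, a $1$-Lipschitz map $\Gamma:\cH\to\cH^n$, and random contractions $p\in\cM_{1\times n}(\cL_d)$ and $q\in\cM_{n\times1}(\cL_d)$, such that $\zeta=\Gamma(\xi)$ satisfies
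\[
 \max_\Omega|\zeta|_\rho\leq1,\qquad\|q\xi-\zeta\|_{L^2}\leq\delta,\qquad\|p\zeta-\xi\|_{L^2}\leq\delta,\qquad\E\|p\|_\rho^2\leq K.
\]
\end{proposition}

\begin{proof}
Put $N_i=(4/3)^i(80/\delta)^2$ for $i\geq0$. A column $a$ over $\cL_d$ has $\|ae_w\|=\|ae_\varnothing\|$ for every $w$, so $\|a(\sum e_w\otimes y_w)\|\leq\|ae_\varnothing\|\sum\|y_w\|$. Hence $\max_\Omega|\xi|_\tau\leq1$ for a sufficiently large scalar weight $\tau$, and $\xi$ is $(\tau,N_k)$-conditioned for some $k\geq1$.

Apply Lemma~\ref{lem:step} successively with $N=N_k,\dots,N_1$. We obtain random vectors $\xi=\xi_k,\xi_{k-1},\dots,\xi_0$ and random contractions $p_i,q_i$ with
\[
 \|q_i\xi_i-\xi_{i-1}\|_{L^2}\leq6N_i^{-1/2},\qquad\|p_i\xi_{i-1}-\xi_i\|_{L^2}\leq6N_i^{-1/2}.
\]
The last vector $\zeta=\xi_0$ is $(\rho,N_0)$-conditioned for some weight $\rho$, and it is the image of $\xi$ under a composition $\Gamma$ of $1$-Lipschitz maps. Put $q=q_1\cdots q_k$ and $p'=p_k\cdots p_1$. Since all the factors are contractions, the errors add, and both $\|q\xi-\zeta\|_{L^2}$ and $\|p'\zeta-\xi\|_{L^2}$ are at most
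\[
 \sum_{i\geq1}6N_i^{-1/2}<40N_0^{-1/2}=\delta/2.
\]

Finally let $A=2^{N_0}$ and $\sigma=|\zeta|_\rho^*+A$, so that $\E\sigma\leq2A$. At each point of $\Omega$, apply Lemma~\ref{lem:peak} to $\zeta$ with $\alpha^2=8A\sigma/\delta^2$ and $\beta^2=\delta^2\sigma/(8A)$. This gives a random contraction $u$ with
\[
 \|(I-u)\zeta\|_{L^2}\leq\delta/2,\qquad\E\|u\|_\rho^2\leq16A^2/\delta^2.
\]
Take $p=p'u$ and $K=16A^2/\delta^2$.
\end{proof}

\section{Cutoffs for random sums}
\label{sec:random}

A vector-valued function $f$ on $\Omega$ has a Walsh expansion $f=\sum_J\ep_Jf_J$, where $J\subset\{1,\dots,m\}$ and $\ep_J=\prod_{i\in J}\ep_i$. We call $f$ {\em affine} if $f_J=0$ for $|J|\geq2$.

For $0<s<1$, let $\ep'$ be obtained from $\ep$ by changing each sign independently with probability $(1-s)/2$. Then $\ep'$ is also uniformly distributed, and the {\bf noise operator} is
\[
 (\cN_sf)(\ep)=\E\big(f(\ep')\mid\ep\big)=\sum_Js^{|J|}\ep_Jf_J.
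\]

\begin{lemma}\label{lem:walsh}
Let $a_1,\dots,a_m$ be operators on a Hilbert space with $\rc a\leq1$, and put $G=\sum\ep_ia_i$. For every random vector $f$ in that space,
\[
 \|Gf\|_{L^2}^2\leq4\sum_J(|J|+1)\|f_J\|^2.
\]
\end{lemma}

\begin{proof}
We have $Gf=g+h$, where $g_J=\sum_{i\in J}a_if_{J\setminus\{i\}}$ and $h_J=\sum_{i\notin J}a_if_{J\cup\{i\}}$. The Cauchy--Schwarz inequality and the column bound give
\[
 \sum_J\|g_J\|^2\leq\sum_J|J|\sum_{i\in J}\|a_if_{J\setminus\{i\}}\|^2\leq\sum_J(|J|+1)\|f_J\|^2.
\]
The row bound gives
\[
 \sum_J\|h_J\|^2\leq\sum_J\sum_{i\notin J}\|f_{J\cup\{i\}}\|^2=\sum_J|J|\,\|f_J\|^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:cutoff}
For each $0<\delta<1$ there is a constant $\lambda=\lambda(\delta)$ with the following property. Let $a_1,\dots,a_m\in\cL_d$ with $\rc a\leq1$, put $G=\sum\ep_ia_i$, and let $\xi:\Omega\to\cH$ be affine with $\|\xi\|_{L^2}\leq1$. Then there is a random contraction $\chi\in\cL_d$ such that
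\[
 \max_\Omega\|G\chi\|\leq\lambda,\qquad\|\xi-\chi\xi\|_{L^2}\leq6\delta.
\]
\end{theorem}

\begin{proof}
Discarding the long words in $\xi$ preserves the hypotheses, and $\|I-\chi\|\leq2$. So it suffices to obtain the bound $5\delta$ when the values of $\xi$ are polynomial vectors. Take $K,\rho,\Gamma,\zeta,p,q$ from Proposition~\ref{prop:precondition}.

The row $p$ may be strongly correlated with $G$, so we smooth it. Let $s=1-\delta^2/2$ and $\tilde p=\cN_sp$; this is again a random contraction. Since $\Gamma$ is $1$-Lipschitz,
\[
 \|p(\ep')\zeta(\ep)-\xi(\ep)\|\leq\|p(\ep')\zeta(\ep')-\xi(\ep')\|+2\|\xi(\ep)-\xi(\ep')\|.
\]
Since $\xi$ is affine, $\E\|\xi(\ep)-\xi(\ep')\|^2\leq2(1-s)=\delta^2$. Taking the conditional expectation given $\ep$, we find
\begin{equation}\label{eqn:smoothed}
 \|\tilde p\zeta-\xi\|_{L^2}\leq3\delta.
\end{equation}
For every $k\geq0$ we have $(k+1)s^{2k}\leq(1-s^2)^{-1}\leq2/\delta^2$. Apply Lemma~\ref{lem:walsh} to $\tilde px_j=\cN_s(px_j)$ for each column $x_j$ of $\rho^{1/2}$, and sum over $j$. This gives
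\begin{equation}\label{eqn:cost}
 \E\|G\tilde p\|_\rho^2\leq\frac8{\delta^2}\,\E\|p\|_\rho^2\leq\frac{8K}{\delta^2}.
\end{equation}

Put $\lambda=\sqrt{8K}/\delta^2$. At each point of $\Omega$, apply Lemma~\ref{lem:truncate} to $g=G\tilde p/\lambda$. We get a random contraction $c$ with $\|G\tilde pc\|\leq\lambda$. Since $|\zeta|_\rho\leq1$, \eqref{eqn:basic} and \eqref{eqn:cost} show that
\[
 \|(I-c)\zeta\|_{L^2}^2\leq\E\|I-c\|_\rho^2\leq\lambda^{-2}\,\E\|G\tilde p\|_\rho^2\leq\delta^2.
\]
Let $\chi=\tilde pcq$. Then $\|\chi\|\leq1$ and $\|G\chi\|\leq\lambda$. Moreover
\[
 \xi-\chi\xi=(\xi-\tilde p\zeta)+\tilde p(I-c)\zeta+\tilde pc(\zeta-q\xi),
\]
and by \eqref{eqn:smoothed} this has $L^2$ norm at most $3\delta+\delta+\delta$.
\end{proof}

\section{Proof of Theorem \ref{thm:ball}}
\label{sec:ball}

\begin{proof}
Let $\lambda=\lambda(1/72)$ be given by Theorem~\ref{thm:cutoff}, and put $C=2\lambda$. Sending a tuple to its column and its row identifies $E=(\cL_d^m,\rc\cdot)$ isometrically with a weak-$*$ closed subspace of
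\[
 B(\cF,\cF^m)\oplus_\infty B(\cF^m,\cF).
\]
For $F:\Omega\to\cL_d$ write $\widehat F=(\E(\ep_iF))_{i=1}^m$. The set
\[
 \mathcal C=\{\widehat F:\max_\Omega\|F\|\leq C\}\subset E
\]
is convex, balanced and weak-$*$ compact. We must show that it contains the unit ball of $E$. If it does not, there is a weak-$*$ continuous functional $\omega$ on $E$ with
\begin{equation}\label{eqn:separate}
 \sup_{\mathcal C}|\omega|<\|\omega\|=1.
\end{equation}

Extend $\omega$ to a weak-$*$ continuous functional of norm at most $2$ on the ambient space, and factor the two resulting trace class operators into Hilbert--Schmidt operators. We obtain vectors $x_0,\dots,x_m,y_0,\dots,y_m\in\cH$ with $\sum\|x_i\|^2\leq1$ and $\sum\|y_i\|^2\leq4$, such that
\[
 \omega(b)=\sum_{i=1}^m\langle b_ix_0,y_i\rangle+\sum_{i=1}^m\langle b_ix_i,y_0\rangle\qquad(b\in E).
\]
Define affine random vectors in $\cH\oplus\cH\cong\cH$ by
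\[
 \xi=x_0\oplus\sum_{i=1}^m\ep_ix_i,\qquad\eta=\Big(\sum_{i=1}^m\ep_iy_i\Big)\oplus y_0.
\]
Then $\|\xi\|_{L^2}\leq1$, $\|\eta\|_{L^2}\leq2$, and $\omega(\widehat F)=\E\langle F\xi,\eta\rangle$ for every $F$.

By compactness there is $a\in E$ with $\rc a\leq1$ and $\omega(a)=1$. Put $G=\sum\ep_ia_i$, so that $\widehat G=a$. Take $\chi$ from Theorem~\ref{thm:cutoff}, and put $F=G\chi$. Lemma~\ref{lem:walsh}, applied to the adjoints $a_i^*$, gives $\|G^*\eta\|_{L^2}\leq4\sqrt2$. Hence
\[
 |1-\omega(\widehat F)|=|\E\langle\xi-\chi\xi,G^*\eta\rangle|\leq\frac{4\sqrt2}{12}<\frac12.
\]
Thus $2\widehat F\in\mathcal C$ and $|\omega(2\widehat F)|>1$, contradicting \eqref{eqn:separate}.
\end{proof}

\section{Boundary interpolation and matrix-valued functions}
\label{sec:boundary}

Evaluation at a point of $\B^d$ is a weak-$*$ continuous, completely contractive homomorphism of $\cL_d$. A tuple $X\in\cM_n^d$ is an {\em irreducible row co-isometry} if $\sum X_iX_i^*=I$ and the $X_i$ generate $\cM_n$ as an algebra. The asymptotics of the elementary Pick matrix at such a point yield the following.

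\begin{theorem}[{\cite[Section 3]{AJP20}}]\label{thm:AJP}
Let $X\in\cM_n^d$ be an irreducible row co-isometry, let $Y\in\cM_{k\times l}\otimes\cM_n$, and let $\gamma>\|Y\|$. For every $t<1$ sufficiently close to $1$ there is $f\in\cM_{k\times l}(\cL_d)$ with $f(tX)=Y$ and $\|f\|<\gamma$.
\end{theorem}

We upgrade this from a single matrix target to a matrix-valued analytic function, with linear dependence on the data. Let $A(\D)$ denote the disk algebra.

\begin{proposition}\label{prop:transfer}
Let $n\geq1$ and $\gamma>1$. There are linear maps
\[
 \Lambda_s:\cM_n(A(\D))\to\cL_2,\qquad Q_s:\cL_2\to\cM_n(H^\infty)\qquad(0<s<1)
\]
with $\|\Lambda_s\|_{cb}\leq\gamma^2$ and $\|Q_s\|\leq1$, such that
\[
 \lim_{s\nearrow1}(Q_s\Lambda_sg)(z)=g(z)\qquad\text{for all }g\in\cM_n(A(\D)),\ z\in\D.
\]
\end{proposition}

\begin{proof}
Let $U\in\cM_n$ be a diagonal unitary with distinct eigenvalues, and let $V$ be the cyclic shift of the standard basis $\mathbf e_1,\dots,\mathbf e_n$ of $\C^n$. The powers of $U$ span the diagonal matrices, so $X=(U,V)/\sqrt2$ is an irreducible row co-isometry. Put
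\[
 Z=\sum_{i=1}^2\overline{X_i}\otimes L_i,\qquad T=\sum_{i=1}^2\overline{X_i}\otimes X_i,\qquad\nu=\frac1{\sqrt n}\sum_{j=1}^n\mathbf e_j\otimes\mathbf e_j.
\]
Then $Z\in\cM_n(\cL_2)$ is an isometry, $Z(zX)=zT$ for $z\in\D$, and $T\nu=\nu$.

The block row $(\mathbf e_i\nu^*)_{i=1}^n$ and the block column $(\nu\mathbf e_j^*)_{j=1}^n$ have norm $1$. Interpolate them at $tX$ by Theorem~\ref{thm:AJP}, and compose the interpolants with the dilation $x\mapsto tx$ of $\B^2$. We obtain a row $p$ with blocks $p_i\in\cM_{1\times n}(\cL_2)$ and a column $q$ with blocks $q_j\in\cM_{n\times1}(\cL_2)$, such that $\|p\|,\|q\|\leq\gamma$ and
\begin{equation}\label{eqn:limits}
 p_i(zX)\to\mathbf e_i\nu^*,\qquad q_j(zX)\to\nu\mathbf e_j^*\qquad\text{as }z\to1\text{ in }\D.
\end{equation}

Let $\varphi_s(z)=(z+s)/(1+sz)$, and define
\[
 \Lambda_sg=\sum_{i,j=1}^np_i\,(g_{ij}\circ\varphi_s^{-1})(Z)\,q_j,\qquad(Q_sf)(z)=f(\varphi_s(z)X).
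\]
Clearly $\|Q_s\|\leq1$, and the matrix form of von Neumann's inequality gives $\|\Lambda_s\|_{cb}\leq\gamma^2$. Fix $z\in\D$ and write $z_s=\varphi_s(z)$. Then
\[
 (Q_s\Lambda_sg)(z)=\sum_{i,j}p_i(z_sX)\,M_{ij}\,q_j(z_sX),\qquad M_{ij}=(g_{ij}\circ\varphi_s^{-1})(z_sT).
\]
The block matrix $(M_{ij})$ has norm at most $\|g\|$ for every $s$, and $M_{ij}\nu=g_{ij}(z)\nu$. Thus $\sum_{i,j}\mathbf e_i\nu^*M_{ij}\nu\mathbf e_j^*=g(z)$. Since $z_s\to1$, the conclusion follows from \eqref{eqn:limits}.
\end{proof}

\section{Proof of Theorem \ref{thm:GT}}
\label{sec:GT}

\begin{proof}
We first transfer the Khintchine property. Closed balls of $H^\infty(B(\ell^2))$ are compact for pointwise weak operator convergence, and we take cluster points in this topology.

Let $a_1,\dots,a_m\in\cM_n(A(\D))$. Apply Theorem~\ref{thm:ball} to the elements $\Lambda_sa_i\in\cL_2$, obtaining $F_s:\Omega\to\cL_2$. Then
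\[
 \max_\Omega\|Q_sF_s\|\leq C\gamma^2\rc a,\qquad\E(\ep_iQ_sF_s)=Q_s\Lambda_sa_i.
\]
Taking cluster points as $s\to1$, and then as $\gamma\to1$, gives $F:\Omega\to\cM_n(H^\infty)$ with $\E(\ep_iF)=a_i$ and $\max_\Omega\|F\|\leq C\rc a$. For general $a_i\in H^\infty(B(\ell^2))$, apply this to the upper left $n\times n$ corners of $a_i((1-\frac1n)z)$, and take a cluster point as $n\to\infty$.

For $|z|=1$ let $D_z=\operatorname{diag}(z,z^2,\dots)$. If $a\in\cT$, then $D_z^*aD_z=(a_{jk}z^{k-j})$ is the boundary function of an element of $H^\infty(B(\ell^2))$, and this embedding preserves $\rc\cdot$. The weak integral $g\mapsto\int D_zg(z)D_z^*\,\frac{|dz|}{2\pi}$ is a contractive left inverse with values in $\cT$. So $\cT$ also has the Khintchine property with constant $C$.

The remaining deductions follow standard lines; compare \cite{Pis78,Pis12}. Given a tuple $a$, let $F$ be supplied by the Khintchine property.

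(a) Let $\omega_1,\dots,\omega_m\in\cA^*$. If $\sum\|a_i\|^2\leq1$, then $\rc a\leq1$, and so
\[
 \Big|\sum\omega_i(a_i)\Big|=\Big|\E\Big(\sum\ep_i\omega_i\Big)(F)\Big|\leq C\,\E\Big\|\sum\ep_i\omega_i\Big\|.
\]
The supremum of the left side over such $a$ is $(\sum\|\omega_i\|^2)^{1/2}$.

(b) By Bessel's inequality, $\sum\|u(a_i)\|^2\leq\E\|u(F)\|^2\leq C^2\|u\|^2\rc a^2$.

(c) Suppose first that $\Phi$ has finite rank. Let $\kappa$ be the supremum of $|\sum\Phi(a_i,b_i)|$ over all finite sequences with $\rc a,\rc b\leq1$. It is finite, by (b) applied to linear functionals. Given such $a$ and $b$, take corresponding functions $F$ and $F'$ bounded by $C$. Replacing $F$ by $\frac12(F(\ep)-F(-\ep))$, we may assume that $F_J=0$ when $|J|$ is even. Then
\[
 s\sum_i\Phi(a_i,b_i)=\E\,\Phi(\cN_sF,F')-\sum_{|J|\geq3}s^{|J|}\Phi(F_J,F'_J).
\]
Since $\sum F_J^*F_J=\E F^*F$ and $\sum F_JF_J^*=\E FF^*$, we have $\rc{(F_J)}\leq C$, and likewise for $F'$. Hence
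\[
 s\kappa\leq C^2\|\Phi\|+s^3C^2\kappa.
\]
The choice $s=1/(2C)$ gives $\kappa\leq3C^3\|\Phi\|$.

Each of the three algebras carries finite rank contractions $\Sigma_k$ which converge to the identity pointwise in the weak-$*$ topology: Ces\`aro means, finite corners, or both. For general $\Phi$, apply the finite rank case to $\Phi(\Sigma_k\,\cdot\,,\Sigma_l\,\cdot\,)$, let $k\to\infty$, and then let $l\to\infty$.
\end{proof}

\section{Further remarks on the approximation property}
\label{sec:remarks}

Weak-$*$ continuity was used in Theorem~\ref{thm:GT}(c) only to approximate $\Phi$ by forms of finite rank. We do not know whether it can be dropped. The next result shows that, for $d\geq2$, one cannot remove it by appealing to the approximation property of $\cL_d$.

\begin{theorem}\label{thm:AP}
If $d\geq2$, then $\cL_d$ has a complemented subspace isomorphic to the $\ell^\infty$-sum $\prod_n\cM_n$. Consequently $\cL_d$ fails the approximation property.
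\end{theorem}

\begin{proof}
The points $z_n=1-2^{-n}$ form an interpolating sequence in $\D$. By P.~Beurling's theorem \cite[Theorem VII.2.1]{Gar81}, there are $\beta_k\in H^\infty$ and $M\geq1$ with $\beta_k(z_n)=\delta_{kn}$ and $\sum_k|\beta_k|\leq M$ on $\D$. If $A$ is a strict contraction or $A=L_1$, then von Neumann's inequality shows that $\beta(A)=(\beta_k(A))_k$ has row and column norm at most $M$. By its power series, $\beta(A)$ is continuous in both norms as a function of the strict contraction $A$.

Let $U_n,V_n\in\cM_n$ be as in the proof of Proposition~\ref{prop:transfer}. Then
\[
 X^{(n)}=\big(z_nU_n,\ (1-z_n^2)^{1/2}V_n,\ 0,\dots,0\big)
\]
is an irreducible row co-isometry. For $t_n$ close to $1$, Theorem~\ref{thm:AJP} gives a row $p^{(n)}$ and a column $q^{(n)}$ over $\cL_d$, of length $n$ and norm less than $2$, whose values are the matrix units
\[
 p_i^{(n)}(t_nX^{(n)})=E_{i1},\qquad q_j^{(n)}(t_nX^{(n)})=E_{1j}.
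\]
Choosing first $U_n$ close to $I$ and then $t_n$ close to $1$, we arrange that $\beta(t_nz_nU_n)$ is within $1/(16M)$ of $\beta(z_nI)$ in both norms.

For $Y=(Y_k)\in\prod\cM_k$ and $f\in\cL_d$ define
\[
 \Lambda Y=\sum_k\beta_k(L_1)\,p^{(k)}Y_kq^{(k)}\,\beta_k(L_1),\qquad Qf=\big(f(t_nX^{(n)})\big)_n.
\]
The sum is the product of a bounded row, a block diagonal operator and a bounded column. So it converges weak-$*$, and $\|\Lambda\|\leq4M^2$. At the point $t_nX^{(n)}$, the block diagonal factor has norm at most $4\|Y\|$, and its $n$th block is $Y_n$. Therefore
\[
 \|(Q\Lambda Y)_n-Y_n\|\leq2\cdot\frac1{16M}\cdot4\|Y\|\cdot M=\frac12\|Y\|.
\]
Thus $Q\Lambda$ is invertible, and $\Lambda(Q\Lambda)^{-1}Q$ is a projection of $\cL_d$ onto a copy of $\prod\cM_n$.

Taking finite corners embeds $B(\ell^2)$ in $\prod\cM_n$, and a weak-$*$ limit along a free ultrafilter is a left inverse. So $B(\ell^2)$ is isomorphic to a complemented subspace of $\cL_d$. It fails the approximation property by Szankowski's theorem \cite{Sza81}, and hence so does $\cL_d$.
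\end{proof}

The same functions show that neither half of $\rc\cdot$ can be omitted from Theorem~\ref{thm:GT}(b) when $d\geq2$. The contraction $u(f)=f(t_nX^{(n)})\mathbf e_1$ has $\sum_i\|u(p_i^{(n)})\|^2=n$, although $p^{(n)}$ has row norm less than $2$. The map $u(f)=f(t_nX^{(n)})^T\mathbf e_1$ does the same for the column $q^{(n)}$. The second example is the one by which \cite{AJP20} disproves the column-row property.

\end{document}
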